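\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ai}{\mathfrak{i}}
\newcommand{\aj}{\mathfrak{j}}
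\newcommand{\tr}{\mathfrak{t}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\hq}{/\!\!/}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\BTop}{\mathrm{BTop}}
\newcommand{\Orth}{\mathrm{O}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\Tsm}{T^{\mathrm{sm}}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\colim}{colim}

\begin{document}
\title{The rational homotopy groups of $\Top(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute all the rational homotopy groups of the homeomorphism groups of $\R^4$ and $S^4$. Beyond those of the orthogonal groups, they consist of the homology of Kontsevich's even graph complex and one class for each higher Pontryagin class. This is the genus zero case of a computation of the homology of framed Torelli spaces of topological 4-manifolds.
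\end{abstract}

\maketitle

\section{Introduction}

For a compact topological manifold $N$, write $\Homeo(N,\partial N)$ for the group of homeomorphisms fixing $\partial N$ pointwise, and write $\Top(d)$ for the group of homeomorphisms of $\R^d$. Both carry the compact-open topology. If $N$ is a simply connected 4-manifold, the path components of $\Homeo(N,\partial N)$ are understood. They were determined by Freedman, Perron, and Quinn~\cite{Fre,Per,Qui} in the closed case (see also~\cite{GGHKP}), and by Orson and Powell~\cite{OP} in general. We study the higher homotopy groups. The basic example is $\Homeo(S^4)$, which fibres over $S^4$ with fibre $\Top(4)$. The group $\Top(4)$ is also the structure group of the tangent bundle of a topological 4-manifold, so it enters the study of every family of such manifolds.

The map $\Top(4)/\Orth(4)\to\Top/\Orth$ is 5-connected~\cite[Theorem~8.7A]{FQ}. So for $j\leq5$ the group $\pi_j\BTop(4)\otimes\Q$ vanishes, except that it is $\Q^2$ when $j=4$. In higher degrees the literature provides only nonvanishing results. Galatius and Randal-Williams~\cite{GRW3} proved that the Pontryagin classes are algebraically independent on $\BTop(4)$. Lin and Xie~\cite{LX} obtained nonzero rational homotopy classes from Watanabe's bundles~\cite{Wat}, which are built from trivalent graphs.

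The full answer involves graphs of arbitrary valence. Let $\GC$ be Kontsevich's \emph{even graph complex}~\cite{Kon}. It is spanned over $\Q$ by the finite connected graphs without loops whose vertices have valence at least three. The edges are ordered, and reordering them multiplies a graph by the sign of the permutation. A graph with $E$ edges and $V$ vertices has degree $3E-4V$, and the differential is the sum over all ways to split a vertex into two vertices joined by an edge. This complex is finite dimensional in each degree. Our main result is the following.

\begin{theoremalpha}\label{thmA}
For every $j\geq5$ the stabilisation map
\[
\pi_j\BTop(4)\otimes\Q\longrightarrow\pi_j\BTop\otimes\Q\cong\begin{cases}\Q&\text{if $4\mid j$,}\\0&\text{otherwise,}\end{cases}
\]
is surjective, and its kernel is isomorphic to $H_{j-5}(\GC)$.
\end{theoremalpha}

With the tables of graph homology in~\cite{BM,BrW}, the first ranks are as follows.
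\[
\begin{array}{c|ccccccccccc}
j&4&5&6&7&8&9&10&11&12&13&14\\ \hline
\dim\pi_j\BTop(4)\otimes\Q&2&0&0&1&1&0&1&1&1&0&2
\end{array}
\]

Theorem~\ref{thmA} comes from a statement about compact 4-manifolds. Let $W_g$ be the complement of an open ball in $\#^gS^2\times S^2$. The \emph{framed Torelli space} $T(W_g)$ classifies topological $W_g$-bundles, trivial on the boundary, with a trivialisation of the homology of the fibres and a framing of the vertical tangent bundle in a fixed homotopy class (Definition~\ref{def:T}). By the Alexander trick, $T(W_0)\simeq\Omega^4_0\Top(4)$. For a lattice $H$ there is a complex $\cG(H)$ of graphs with hairs labelled by $H$ (Definition~\ref{def:G}).

\begin{theoremalpha}\label{thmB}
For every $g\geq0$ there is an isomorphism of graded vector spaces
\[
H_*(T(W_g);\R)\cong H_*\big(\cG(H_2(W_g))\big)\otimes\Lambda[x_3,x_7,x_{11},\dots],
\]
where the exterior generator $x_i$ has degree $i$.
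\end{theoremalpha}

There is no stable range in Theorem~\ref{thmB}, and the heart of the proof is the passage from large genus back to genus $g$. We first prove a disjunction theorem for 2-handles (Theorem~\ref{thm:disjunction}): the cube of Torelli spaces obtained by omitting subsets of $r$ handles has no total homology below degree $2r/3$. The core of this is Proposition~\ref{prop:cone}, which embeds a disc in the complement of many mutually intersecting discs. Finger moves make the fundamental group of that complement nilpotent, so Freedman's theorem applies.

A copy of $S^2\times S^2$ has two handles, and either of them alone can be cancelled by a 3-handle. Because $2\cdot\frac23>1$, this lets us recover the homology of $T(W_g)$ from a cube of its infinite stabilisations (Lemma~\ref{lem:descent}). It remains to identify that cube. We show that after stabilisation it can be replaced by its smooth counterpart, and then map it to a cube of graph complexes by configuration space integrals. The theorem of Galatius and Randal-Williams~\cite{GRW2}, together with a second use of disjunction, shows that this map is an equivalence.

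\subsection{Homeomorphisms of $\R^4$ and $S^4$}

We record two consequences of Theorem~\ref{thmA}.

\begin{corollaryalpha}\label{corC}\leavevmode
\begin{enumerate}
\item For every $k\geq1$ there is a topological $\R^4$-bundle over $S^{4k}$ with $p_k\neq0$.
\item For $j\geq1$ we have
\[
\pi_j(\Top(4)/\Orth(4))\otimes\Q\cong H_{j-4}(\GC)\oplus\begin{cases}\Q&\text{if $j=7,11,15,\dots$,}\\0&\text{otherwise,}\end{cases}
\]
and $\pi_j\Homeo(S^4)\otimes\Q$ is the direct sum of this group and $\pi_j\Orth(5)\otimes\Q$.
\end{enumerate}
\end{corollaryalpha}

Weiss~\cite{Wei} discovered that Pontryagin classes of $\R^d$-bundles over spheres can be nonzero beyond the range allowed for vector bundles, when $d$ is large. Krannich and Kupers~\cite{KK} proved the analogue of the first item for $d\geq6$.

\subsection{Relation to earlier work}

The idea of studying the disc by means of manifolds of large genus is due to Weiss~\cite{Wei}. Its framed form is due to Kupers and Randal-Williams~\cite{KRW2}, who determined the rational homotopy groups of diffeomorphism groups of discs of even dimension at least six, outside certain bands of degrees. Botvinnik and Watanabe~\cite{BoW} constructed chains from graphs of higher valence in sufficiently large dimensions. The work in~\cite{Wei,KRW2} relies on embedding calculus, and so on multiple disjunction in codimension at least three~\cite{GK}. Our disjunction theorem takes over that role in codimension two. Its proof is modelled on the complexes of embedded handles in~\cite{GRW1}. Other borrowed ideas are credited where they are used.

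Our argument identifies the groups in Theorems~\ref{thmA} and~\ref{thmB} only as vector spaces, and leaves the following open.

\begin{question}
Does the Whitehead product on $\pi_*\BTop(4)\otimes\Q$ correspond to the usual Lie bracket on graph homology?
\end{question}

\subsection*{Organisation}
Section~\ref{sec:conv} contains definitions. In Section~\ref{sec:main} we state the two main technical results and deduce Theorems~\ref{thmA} and~\ref{thmB} from them. Sections~\ref{sec:cone} and~\ref{sec:disj} prove the first, the disjunction theorem. Section~\ref{sec:smoothing} treats stable smoothing and Section~\ref{sec:integrals} constructs the integrals. These are combined in Section~\ref{sec:stable} to prove the second, the stable comparison.

\section{Conventions and definitions}\label{sec:conv}

Chains and homology have real coefficients, with two exceptions: $H_2$ of a 4-manifold is integral, and so is all homology in Section~\ref{sec:cone}. Fibres, cofibres, and pushouts of spaces and chain complexes are homotopy ones. Anything defined rel.\ boundary is standard near the boundary. Embeddings are locally flat. We freely use normal bundles and transversality~\cite[Chapter~9]{FQ}, and isotopy extension~\cite{EK}. By \cite[Theorem~8.7A]{FQ}, $\pi_i(\Top(4)/\Orth(4))$ is $\Z/2$ for $i=3$ and is trivial for the other $i\leq4$.

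\subsection{Model manifolds and their automorphisms}

A \emph{model} is a 4-manifold $N$ obtained from $D^4$ by attaching 2-handles $h_i$ along a 0-framed split union of unknots and Hopf links. For example, $g$ Hopf links give $W_g$. Let $D_i$ be the cocore of $h_i$, and let $e_i\colon S^2\to N$ be its core, capped off in $D^4$. The $e_i$ give a homotopy equivalence $\bigvee S^2\simeq N$. For a set $J$ of handles, $N_J\subseteq N$ is the model obtained by \emph{omitting} the handles in $J$.

Let $G(N)$ be the identity component of $\Homeo(N,\partial N)$, and let $A(N)$ be the identity component of the monoid $\Map_\partial(N,N)$ of self-maps rel.\ boundary. We need the following case of~\cite[Theorem~A and Corollary~C]{OP}.

\begin{theorem}[Orson-Powell]\label{thm:OP}
A homeomorphism of a model $N$ that lies in $A(N)$ lies in $G(N)$. The group $\pi_0\Homeo(W_g,\partial W_g)$ is the isometry group of $H_2(W_g)$.
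\end{theorem}

Up to homotopy, $N$ is obtained from $\partial N$ by attaching the cocores and one 4-cell. Adding a 2-sphere $y$ to $D_i$ changes the attaching map of the 4-cell by the Whitehead product $[e_i,y]$. This follows by computing cup products; there is no term $y\circ\eta$, because $e_i\cdot e_i=0$. So there is a fibre sequence
\begin{equation}\label{eq:cells}
\Map_\partial(N,N)\longrightarrow\textstyle\prod_i\Omega^2N\xrightarrow{\ \beta\ }\Omega^3N,\qquad \beta_*\big(\sum e_i\otimes y_i\big)=\sum\pm[e_i,y_i],
\end{equation}
where the formula holds on homotopy groups of positive degree, based at the identity.

Fix a smooth framing of $N$. Nested manifolds are always framed compatibly. Let $\Fr(N)\simeq\Map_*(N/\partial N,\Top(4))$ be the space of framings of the topological tangent bundle that agree with the fixed one on $\partial N$. There is a fibre sequence
\begin{equation}\label{eq:framings}
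\Omega^4\Top(4)\longrightarrow\Fr(N)\longrightarrow\textstyle\prod_i\Omega^2\Top(4).
\end{equation}
We have $\pi_2\Top(4)=0$, and the top cell of $N/\partial N$ is attached by a sum of Whitehead products. Hence $\pi_0\Fr(N)=\pi_4\Top(4)$, independently of $N$.

\begin{definition}\label{def:T}
Let $\Fr_0(N)$ be the component of the fixed framing. The \emph{framed Torelli space} of $N$ is the homotopy orbit space $T(N):=\Fr_0(N)\hq G(N)$.
\end{definition}

All of these spaces are functorial for inclusions, by extension by the identity.

\subsection{Graphs and cubes}

\begin{definition}\label{def:G}
Let $H$ be a free abelian group with a symmetric bilinear form. The real chain complex $\cG(H)$ is spanned by finite graphs with hairs, where the hairs are labelled multilinearly by $H$. Graphs may be empty or disconnected and may have loops. Every vertex has valence at least three, counting hairs. Edges are ordered up to sign, as in $\GC$. A graph with $E$ edges, $h$ hairs, and $V$ vertices has degree $3E+2h-4V$. The differential is the sum over all ways to split a vertex, plus the sum over all ways to join two hairs into an edge, multiplied by the pairing of their labels.
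\end{definition}

A vertex of valence $k$ with $l$ hairs contributes $\frac32k+\frac12l-4$ to the degree. Since $k\geq\max(3,l)$, this is at least $\frac12$ and at least $\frac23l$. Thus
\begin{equation}\label{eq:degree}
3E+2h-4V\geq\max(V/2,\,2h/3).
\end{equation}
Graphs with loops do not contribute to the homology of $\cG(0)$, by \cite[Proposition~3.4]{Wil}. So $H_*(\cG(0))$ is the graded symmetric algebra on $H_*(\GC)\otimes\R$.

\begin{definition}
A cube of chain complexes is \emph{steep} if, for every $r\geq0$, the total cofibre of each $r$-dimensional face has no homology in degrees less than $2r/3$.
\end{definition}

A cube of abelian groups, indexed by sets $J$ of omitted handles, has \emph{type $I$} if it is constant on the $J$ disjoint from $I$ and zero on the others. It is \emph{split} if it is a direct sum of such cubes. For example $J\mapsto\pi_n(N_J)$ is split, with types $|I|\leq n-1$, by the Hilton-Milnor theorem.

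\begin{lemma}\label{lem:steep}
Steepness is preserved by extensions, retracts, filtered colimits, and tensor products, and by merging several directions of a cube into one. A cube of type $I$ placed in degree $n$ is steep if $2|I|/3\leq n$. In particular $J\mapsto\cG(H_2(N_J))$ is steep.
\end{lemma}

\begin{proof}
The cofibre of a composite is an extension of the two cofibres. This deals with merging. Applied to $f\otimes f'=(\Id\otimes f')(f\otimes\Id)$, it filters the total cofibre of a tensor product by tensor products of total cofibres in complementary sets of directions. The other closure properties are immediate. A face of a cube of type $I$ has zero total cofibre unless its directions lie in $I$. The last assertion follows from~\eqref{eq:degree} by filtering by degree.
\end{proof}

\section{The main technical results and proof of Theorems~\ref{thmA} and~\ref{thmB}}\label{sec:main}

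\subsection{The two main technical results}

\begin{theorem}[Disjunction]\label{thm:disjunction}
For every model $N$, the cube $J\mapsto C_*(T(N_J))$ is steep.
\end{theorem}

Fix $g$. For $J\subseteq\{1,\dots,k\}$, let $W(J)$ be the boundary connected sum of $W_g$ with one \emph{block} for each $i\in J$, where a block consists of countably many copies of $W_1$. Functors are evaluated on $W(J)$ by taking the colimit over finitely many of these copies. Put $\cE:=\prod_{i\geq1}K(\Q,4i-1)$. Write $\mathsf{L}_i\in H^{4i}(\BTop;\Q)$ for the Hirzebruch classes.

\begin{theorem}[Stable comparison]\label{thm:stable}
Fix $g\geq0$ and $k,q\geq1$. There is a zigzag of natural maps between the diagrams
\[
J\mapsto C_*(T(W(J)))\quad\text{and}\quad J\mapsto\cG(H_2(W(J)))\otimes C_*(\cE),\qquad\emptyset\neq J\subseteq\{1,\dots,k\},
\]
both truncated above degree $q$, inducing isomorphisms on homology. Under this zigzag the projection to $C_*(\cE)$ corresponds to a map $T(W(\{1,\dots,k\}))\to\cE$, whose restriction to $T(D^4)=\Omega_0^5\BTop(4)$ has components $\Omega^5\mathsf{L}_{i+1}$.
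\end{theorem}

\subsection{Descent from infinite genus}

For the rest of this section we assume these two theorems. Let $\Phi$ be either of the functors $N\mapsto C_*(T(N))$ and $N\mapsto\cG(H_2(N))\otimes C_*(\cE)$. Set
\[
\cL_k:=\holim_{\emptyset\neq J\subseteq\{1,\dots,k\}}\Phi(W(J)).
\]

\begin{lemma}\label{lem:descent}
If $k>3j$ and $r>3(j+k)$, then $H_j(\Phi(W_g))$ maps isomorphically onto the image of $H_j(\cL_{k+r})\to H_j(\cL_k)$.
\end{lemma}

\begin{proof}
In each copy of $W_1$, call one handle an $a$-handle and the other a $b$-handle. Each block can independently be put in one of the states $\emptyset$, $a$, $b$, $ab$, according to which handles are attached. There are two more states $a^+$ and $b^+$, obtained from $a$ and $b$ by cancelling all the handles with 3-handles. The framing extends over these, since $\pi_2\Orth(4)=0$. The inclusions $\emptyset\to a^+$ and $\emptyset\to b^+$ induce equivalences on $\Phi$. In the variable given by the $i$th block, define
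\[
F_i\Phi:=\fib\big(\Phi(\emptyset)\to\Phi(ab)\big),\qquad F_i'\Phi:=\fib\big(\Phi(a)\sqcup_{\Phi(\emptyset)}\Phi(b)\to\Phi(ab)\big).
\]
The canonical map $F_i\Phi\to\Phi(\emptyset)$ factors, naturally in the other variables, as
\[
F_i\Phi\longrightarrow F'_i\Phi\longrightarrow\Phi(a^+)\sqcup_{\Phi(\emptyset)}\Phi(b^+)\simeq\Phi(\emptyset).
\]

The fibre of $\Phi(W_g)\to\cL_k$ is $F_1\cdots F_k\Phi$. The map $F_1\cdots F_{k+r}\Phi\to F_1\cdots F_k\Phi$ factors through $F_1\cdots F_kF'_{k+1}\cdots F'_{k+r}\Phi$. Now $F'_{k+1}\cdots F'_{k+r}\Phi$ is the $r$-fold desuspension of the total cofibre of a $2r$-cube. That cube is steep, by Theorem~\ref{thm:disjunction} and Lemma~\ref{lem:steep}. Each $F_i$ lowers connectivity by at most one. So our map vanishes on homology in degrees less than $\frac43r-r-k=\frac13r-k$.

By the long exact sequences, the image of $H_j(\cL_{k+r})$ therefore comes from $H_j(\Phi(W_g))$. The same estimate with $(0,k)$ in place of $(k,r)$ gives injectivity.
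\end{proof}

\subsection{The proofs of Theorems~\ref{thmA} and~\ref{thmB}}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Fix $j$, and choose $k$ and $r$ as in Lemma~\ref{lem:descent}. Apply Theorem~\ref{thm:stable} with $k+r$ blocks and $q>j+k+r$. It identifies the maps $H_j(\cL_{k+r})\to H_j(\cL_k)$ for the two choices of $\Phi$. By Lemma~\ref{lem:descent} it identifies the two groups $H_j(\Phi(W_g))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Take $g=0$. The homology of $T(D^4)=\Omega^5_0\BTop(4)$ is the graded symmetric algebra on its real homotopy groups. By Theorem~\ref{thmB} it has the same finite dimensions as the graded symmetric algebra on $H_*(\GC)$ and the classes $x_{4i-1}$. Induction on degree shows that $\pi_j\BTop(4)\otimes\Q$ has the asserted dimension for $j\geq6$. Both sides vanish for $j=5$.

The identification in the previous proof is compatible with the maps to $C_*(\cE)$. So $T(D^4)\to\cE$ is surjective on homology, and $\Omega^5\mathsf{L}_{i+1}\neq0$ for all $i\geq1$. A nonzero primitive rational cohomology class of a connected loop space is nonzero on homotopy groups. Hence $\mathsf{L}_{i+1}$ is nonzero on $\pi_{4i+4}\BTop(4)$, which is the required surjectivity.
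\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
The class $p_k$ detects $\pi_{4k}\BTop\otimes\Q$, and for $k=1$ we may use a vector bundle. This gives the first item. The rational homotopy of $\Orth(4)$ lies in degree three, where it agrees with that of $\Top(4)$. Finally $\Homeo(S^4)/\Orth(5)\simeq\Top(4)/\Orth(4)$, and $\Orth(5)\to\Homeo(S^4)$ is injective on rational homotopy groups. In degree three this holds because $\pi_4(\Top(4)/\Orth(4))=0$, and in degree seven it is seen by evaluating at a point of $S^4$.
\end{proof}

\section{Embedding a disc in the complement of a system of discs}\label{sec:cone}

Fix a model $M$ and $m$ of its handles $h_1,\dots,h_m$. We call $1,\dots,m$ the \emph{colours}. For a set $J$ of colours, a \emph{$J$-embedding} is a germ of an embedding $\varphi\colon\bigcup_{j\in J}h_j\to M$ that is the inclusion near $\partial M$ and has simply connected complement. A map $f\colon M\to M$ rel.\ boundary is \emph{split along $\varphi$} if $f\varphi$ is the inclusion and $f$ takes the complement of $\varphi$ to $M_J$. Let $\Spl(\varphi)$ be the space of such maps together with a homotopy to $\Id_M$ rel.\ boundary. For a point of $\Spl(\varphi)$, the map from the complement to $M_J$ is a homology equivalence by excision, hence a homotopy equivalence.

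A \emph{coloured complex} is a $\Delta$-complex $L$ whose vertices are coloured so that no colour is repeated in a simplex. We include the empty simplex, and write $\col(\sigma)$ for the set of colours of $\sigma$.

\begin{definition}
A \emph{system} on a finite coloured complex $L$ consists of embeddings $\varphi_v$, one for each vertex, that combine to a $\col(\sigma)$-embedding $\varphi_\sigma$ for each simplex $\sigma$, together with a point of $\holim_{\sigma\in L}\Spl(\varphi_\sigma)$. A \emph{move} at $v$ is an isotopy of $\varphi_v$ rel.\ $\partial M$, in the complement of the handles of the adjacent vertices. The splittings are carried along by homotopy lifting, which is possible by isotopy extension.
\end{definition}

\begin{proposition}\label{prop:cone}
Let $L$ be a finite coloured flag simplicial complex in which the colour $m$ does not occur. After finitely many moves, any system on $L$ extends to the cone on $L$ with apex of colour $m$.
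\end{proposition}

The proof occupies this section. Choose a parallel copy $D_v$ of the cocore in each $\varphi_v$, with disjoint boundary circles. After small moves these discs meet only in transverse double points. Adjacent discs are disjoint. Away from $\partial M$, the handles can be shrunk towards the discs by moves, so we do not distinguish between the complements of discs and of handles. For any set $\sigma$ of vertices let $C_\sigma:=M\sm\bigcup_{v\in\sigma}D_v$, and let $C$ be the complement of all the discs. For $\sigma\in L$ write
\[
M_\sigma:=M_{\col(\sigma)},\qquad N_\sigma:=M_{\col(\sigma)\cup\{m\}},\qquad e:=e_m.
\]
The system provides coherent homotopy equivalences $f_\sigma\colon C_\sigma\to M_\sigma$ rel.\ boundary. So we have a map
\[
C\longrightarrow P:=\holim_{\sigma\in L}C_\sigma\simeq\holim_{\sigma\in L}M_\sigma.
\]

\subsection{Limits over $L$}

Let $L_I\subseteq L$ be the full subcomplex on the colours in $I$. Suppose a functor of $\col(\sigma)$ has type $I$ and value $V$. It is a subfunctor of the constant functor, and the quotient is supported on the simplices meeting $L_I$. Hence its derived limits over $L$ are
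\begin{equation}\label{eq:lim}
{\lim}^s=\widetilde H^{s-1}(L_I;V),\qquad\text{and this vanishes for }s>|I|.
\end{equation}
In particular $\lim^s\pi_nM_\sigma=0$ for $s\geq n$. Using the Postnikov towers of the $M_\sigma$, we see that $P$ is connected and that $\pi_1P\to\lim^1\pi_2M_\sigma$ is onto. The $M_\sigma$ are simply connected, so these towers also show that $P$ is a nilpotent space with finitely generated fundamental group.

\subsection{Finger moves}

A \emph{finger move} will always push a disc $D_u$ through a disc $D_v$, where $u$ and $v$ are distinct and not adjacent. This is a move at $u$. It is supported in a ball $U$ around an arc from $D_u$ to $D_v$. Deleting $U$ from those $C_\sigma$ with $u\in\sigma\in L$ does not change their homotopy types, so the move does not change $P$. Since $C\sm U\to C$ is 2-connected, the move induces a map $\pi_2(P,C)\to\pi_2(P,C')$, where $C'$ is the new complement. The use of finger moves to simplify a complement goes back to Casson.

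\begin{lemma}\label{lem:finger}
The map $\pi_1C\to\pi_1P$ is onto, and any finite subset of $\pi_2(P,C)$ can be killed by finger moves.
\end{lemma}

\begin{proof}
For a simplicial complex $K$ on a subset of the vertices of $L$, let $F(K)$ be the fibre of $C\to\holim_{\sigma\in K}C_\sigma$. In the cube $\sigma\mapsto C_\sigma$, edges are 1-connected, squares are 3-cocartesian, and larger faces are cocartesian, as there are no triple points. By the higher Blakers-Massey theorem \cite[Theorem~2.5]{Goo}, if every $r$-dimensional face of a cube is $r$-cocartesian, for all $r\geq1$, then the cube is 1-cartesian. Pass from $K$ to the full simplex by adding one simplex at a time. Each step changes the limit by a 1-connected map, so $F(K)$ is connected. Taking $K=L$ proves the first claim.

The space $F(K\cup K')$ is the pullback of $F(K)\to F(K\cap K')\leftarrow F(K')$. It is connected, so the images of $\pi_1F(K)$ and $\pi_1F(K')$ generate $\pi_1F(K\cap K')$. Let $K_{uv}$ consist of all sets of vertices not containing both $u$ and $v$. As $L$ is flag, it is the intersection of the $K_{uv}$ over the non-adjacent pairs. So $\pi_2(P,C)=\pi_1F(L)$ is generated by the images of the groups $\pi_1F(K_{uv})$.

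Let $Z$ be the complement of the discs other than $D_u$ and $D_v$. Then $\pi_1F(K_{uv})$ is the triad group $\pi_3(Z;Z\sm D_u,Z\sm D_v)$. By general position it is a quotient of the corresponding group for $Z\sm(D_u\cap D_v)$, which is the union of the two subspaces. By Brown and Loday~\cite{BL}, the latter group is the nonabelian tensor product of $\pi_2(Z\sm D_u,C)$ and $\pi_2(Z\sm D_v,C)$, via the generalised Whitehead product. It is therefore generated by the products of a based meridian disc of $D_u$ with a based meridian disc of $D_v$.

Such a generator comes from a ball $U$ around an arc from $D_u$ to $D_v$. The pullback of $U\sm D_u\to U\leftarrow U\sm D_v$ is a torus. After the finger move along the arc, $C'\cap U$ has fundamental group $\Z^2$, so its map to this torus is 2-connected. Thus the generator dies.
\end{proof}

The group $\pi_1P$ is finitely presented. So after finger moves we may assume that
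\[
\pi:=\pi_1C\cong\pi_1P.
\]
This group is nilpotent, and further finger moves do not change it. The standard cocore $D_m$ and the sphere $e$ lie in every $M_\sigma$, so they define maps to $P$. By Lemma~\ref{lem:finger} we may also assume that they are represented by a disc $d_0$ in $C$, with the standard boundary, and by a sphere $s$ in $C$.

\subsection{Finding embedded discs}

Let $\ai\subseteq\Z[\pi]$ be the augmentation ideal. We use the intersection numbers $\lambda\in\Z[\pi]$ and $\mu\in\Z[\pi]/\{y-\ol y\}$ in $C$. As $M$ is spin, we can represent spheres by framed immersions. Discs homologous to $D_m$ are represented by immersions over which the standard boundary framing extends. Then $\lambda(s,d_0)\in1+\ai$, while $\mu(s)$ and $\mu(d_0)$ lie in the image of $\ai$.

\begin{lemma}\label{lem:embed}
The following holds for all sufficiently large $n_0$. Suppose $x\in\ai$ and $\mu(d_0+xs)$ lies in the image of $\ai^{n_0}$. Then, after finger moves, $C$ contains a framed embedded disc with a geometrically dual sphere, whose class in $P$ is $D_m+xe$.
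\end{lemma}

\begin{proof}
Let $\aj_v$ be the two-sided ideal generated by the elements $1-a$, where $a$ is a meridian of $D_v$. For $\sigma\in L$ we have $\ai=\sum_{v\notin\sigma}\aj_v$, because $C_\sigma$ is simply connected. Expand a power of $\ai$ one factor at a time, using a new vertex at each step for as long as the vertices already used span a simplex. Since $L$ is flag, for $n=\dim L+2$ we obtain
\[
\ai^n\subseteq\textstyle\sum\aj_u\aj_v,
\]
the sum being over distinct non-adjacent $u$ and $v$.

Let $d$ be a generically immersed disc in $C$, and let $a$ and $b$ be any meridians of such $D_u$ and $D_v$. We construct a sphere $t$ with $\lambda(t,d)=(1-a)(1-b)$; it is a Whitney sphere as in~\cite{ST}. Choose an arc from $D_u$ through a point of $d$ to $D_v$, whose two halves determine $a$ and $b$. After an isotopy, the three sheets near this arc are $D_u=\{z_2=0,z_3=2\}$, $d=\{z_1=0,z_3=1\}$, and $D_v=\{z_3=z_4=0\}$. Make two finger moves, along the lines $\{z_1=\pm1,z_2=z_4=0\}$. Between the fingers there is a Whitney disc for $D_u$ and $D_v$ that meets $d$ once. The three sheets meet the boundary of a neighbourhood of this Whitney disc in the Borromean rings. Let $t$ be a 2-sphere in this 3-sphere separating the components on $D_u$ and $D_v$. The third component reads $aba^{-1}b^{-1}$, so its intersection number with $t$ is $1-a+ab-b$, for a suitable orientation and basing of $t$.

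The spheres made in this way are framed, embedded, and mutually disjoint. So, after finger moves, any finitely many elements of $\ai^n$ have the form $\lambda(t_i,d)$, where $\lambda$ and $\mu$ vanish on the submodule generated by the $t_i$.

Since $P$ is nilpotent, $\ai^{n'}\pi_2P=0$ for some $n'\geq1$. Take $n_0\geq n+n'$ and $d=d_0+xs$. Write $\mu(d)=\sum y_i\lambda(t_i,d)$ with $y_i\in\ai^{n'}$. Then $d':=d-\sum y_it_i$ has $\mu(d')=0$, and has the same class in $P$ as $d$. The element $\lambda(s,d')\in1+\ai$ is invertible modulo $\ai^n$. So a multiple of $s$, corrected by Whitney spheres for $d'$, is a framed algebraically dual sphere for $d'$.

Nilpotent groups are good. In a 4-manifold with good fundamental group, an immersed disc with $\mu=0$ and a framed algebraically dual sphere is regularly homotopic rel.\ boundary to an embedding with a geometrically dual sphere \cite[Theorem~10.5]{FQ}, \cite[Theorem~1.2]{KPRT}. Apply this to $d'$.
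\end{proof}

Fix such an $n_0>m$, and call $x$ a \emph{solution} if it satisfies the hypothesis of Lemma~\ref{lem:embed}. We have
\[
\mu(d_0+xs)=\mu(d_0)+x\lambda(s,d_0)+x\mu(s)\ol x.
\]
So adding $y\in\ai^j$ to $x\in\ai$ changes $\mu$ by $y$, modulo $\ai^{j+1}$. By successive approximation, solutions exist. For the same reason:
\begin{equation}\label{eq:adjust}
\text{if $x$ is a solution and $z\in\ai^j$, there is a solution congruent to $x+z-\ol z$ modulo $\ai^{j+1}$.}
\end{equation}
We will use this freedom to make the disc compatible with the maps $f_\sigma$.

\subsection{Self-equivalences over the complement}

Let $r\colon M_\sigma\simeq N_\sigma\vee S^2\to N_\sigma$ be the retraction that kills $e$, chosen independently of $\sigma$. Its fibre is $Y_\sigma\simeq S^2\wedge(\Omega N_\sigma)_+$. The chains on $\Omega N_\sigma$ are naturally equivalent to the tensor algebra $\cT_\sigma$ on the handles of $N_\sigma$. We call these generators \emph{letters}. They are primitive of degree one, and we write $w\mapsto\ol w$ for the antipode. The space $Y_\sigma$ is a wedge of spheres $w\cdot e$ of dimension $|w|+2$, one for each word $w$, where letters act by Whitehead products.

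Let $\cT_I$ be the span of the words that use each colour in $I$ once and no other letters. By~\eqref{eq:lim}, the ring $R:=H_0(\holim_\sigma\cT_\sigma)$ is graded, with
\[
R_j=\bigoplus_{|I|=j}\widetilde H^{j-1}(L_I;\cT_I).
\]
It is generated by $R_1$. Indeed, $L_I$ is a subcomplex of the $(j-1)$-dimensional join of the sets $L_{\{i\}}$, $i\in I$, and restriction is onto on cohomology in degree $j-1$. Also $R_j=0$ for $j\geq m$.

By~\eqref{eq:lim}, $\holim Y_\sigma$ is simply connected. So $\pi=\pi_0\holim\Omega N_\sigma$, and there is a ring homomorphism $\theta\colon\Z[\pi]\to R$. Since $\pi\to R_1$ is onto, $\theta$ induces surjections $\ai^j\to R_j$. These take the involution of $\Z[\pi]$ to the antipode, as both are induced by reversing loops.

Let $\A_\sigma$ be the fibre of $\Map_\partial(M_\sigma,M_\sigma)\to\Map_\partial(M_\sigma,N_\sigma)$ over $r$, that is, the space of lifts of $r$ along $r$ rel.\ boundary. Restriction to $D_m$ gives a map $\A_\sigma\to\Omega^2Y_\sigma$. Composing with the Hurewicz map gives
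\[
\nu\colon\pi_0\holim\A_\sigma\longrightarrow H_2(\holim\widetilde C_*(Y_\sigma))=R.
\]

\begin{lemma}\label{lem:auts}
The only possible nontrivial element of $\pi_0\A_\sigma$ is the pinch map, which changes the identity on a small ball by $e\circ\eta^2$. For $j\geq1$, restriction to $D_m$ and the Hurewicz map induce an isomorphism
\[
{\lim}^j\pi_j\A_\sigma\xrightarrow{\ \cong\ }\{\xi-\ol\xi\mid\xi\in R_j\}.
\]
\end{lemma}

\begin{proof}
As in~\eqref{eq:cells}, there is a fibre sequence $\A_\sigma\to\prod_i\Omega^2Y_\sigma\to\Omega^3Y_\sigma$, where $i$ ranges over the handles of $M_\sigma$. The groups $\pi_*Y_\sigma$ inject into $\pi_*M_\sigma$. So for $j\geq1$ the second map induces
\[
\beta_j\colon H_2(M_\sigma)\otimes\pi_{j+2}Y_\sigma\to\pi_{j+3}Y_\sigma;\qquad e_i\otimes y\mapsto\pm[e_i,y],
\]
and $\pi_j\A_\sigma$ is an extension of $\ker\beta_j$ by $\operatorname{coker}\beta_{j+1}$. These are split functors, the type of an element being the set of colours among its letters. By~\eqref{eq:lim} we may disregard types with $|I|<j$. We use that $[e_i,y\circ\eta]=[e_i,y]\circ\eta$ when $y$ has degree at least three, and the Barcus-Barratt formula~\cite{BB}
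\begin{equation}\label{eq:BB}
[e_i,e\circ\eta]=[e_i,e]\circ\eta\pm[e,[e_i,e]].
\end{equation}

\emph{The cokernel.} By the Hilton-Milnor theorem, the part of $\pi_{j+4}Y_\sigma$ with at least $j$ letters is generated by elements $b$, $b\circ\eta$, and $b\circ\eta^2$, where $b$ is an iterated Whitehead product involving $e$. Unless $b=e$, the Jacobi identity writes $b$ as a sum of terms $\pm[e_i,b']$, with $b'$ involving $e$. The two formulae above then show that the generator lies in the image of $\beta_{j+1}$. So the cokernel does not contribute for $j\geq1$, and for $j=0$ it is generated by $e\circ\eta^2$.

On path components, $\prod_i\Omega^2Y_\sigma\to\Omega^3Y_\sigma$ sends $(n_ie)_i$ to $\sum_in_i[e_i,e]\pm\sum_{i<l}(e_i\cdot e_l)n_in_l[e,e]$. If this vanishes then $n_i=0$ for $i\neq m$, and hence $n_m=0$. This proves the claim about $\pi_0\A_\sigma$.

\emph{The kernel.} The part of the domain of $\beta_j$ with $|I|\geq j$ is generated by elements
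\begin{enumerate}
\item[(a)] $e_i\otimes w\cdot e$, with $|w|=j$;
\item[(b)] $e_i\otimes(w\cdot e)\circ\eta$, with $|w|=j-1$;
\item[(c)] $e_i\otimes[w\cdot e,w'\cdot e]$, with $|w|+|w'|=j-1\geq1$;
\item[(d)] $e\otimes w\cdot e$, with $|w|=j$.
\end{enumerate}
Here $i\neq m$, and in (b)--(d) the $j$ letters are distinct colours. The map in the statement reads off the part (d). Part (a) maps isomorphically onto a summand of $\pi_{j+3}Y_\sigma$ not met by the other parts. So does (b) when $j\geq2$.

Let $j\geq2$ and put $V=\cT_\sigma\cdot e$. Parts (c) and (d) map to the span of the brackets $[w\cdot e,w'\cdot e]$ with $j$ distinct letters. This span embeds in $V\otimes V\subseteq H_*(\Omega Y_\sigma)$. The diagonal action makes $V\otimes V$ a free $\cT_\sigma$-module, with basis the elements $e\otimes w\cdot e$. So $\beta_j$ is injective on (c), and the kernel injects into (d). In the coinvariants of $V\otimes V$, the image of (c) vanishes and $[e,w\cdot e]$ becomes $\pm e\otimes(w+\ol w)\cdot e$. Thus the part (d) of an element of the kernel satisfies $w+\ol w=0$. Up to sign, the antipode permutes the words in $\cT_I$ freely, so this means $w=w'-\ol{w'}$. Conversely every such $w$ occurs, because modulo the image of (c) the Jacobi identity moves letters from one side of a bracket to the other. So the summand of the kernel of type $I$ is $\{w-\ol w\}$, a direct summand of $\cT_I$. Now apply~\eqref{eq:lim}.

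Let $j=1$. The element $[e_i,e]\circ\eta$ has order two, so by~\eqref{eq:BB} the summand of type $\{i\}$ maps isomorphically onto $2\cT_{\{i\}}=\{w-\ol w\}$. The claim follows since $\widetilde H^0(L_{\{i\}})$ is free.
\end{proof}

Suppose that $\psi\in\pi_0\holim\A_\sigma$ is trivial in $\pi_0\A_\sigma$ for all $\sigma$. If $\psi$ is nontrivial, the Postnikov towers give a first nonzero obstruction to its triviality, lying in some $\lim^j\pi_j\A_\sigma$. Then $\nu(\psi)\in R_{\geq j}$, and its component in $R_j$ is the image of this obstruction. By Lemma~\ref{lem:auts} we conclude:
\begin{equation}\label{eq:dichotomy}
\text{either $\psi$ is trivial, or $\nu(\psi)\neq0$ and its lowest term has the form $\xi-\ol\xi$.}
\end{equation}

\subsection{Proof of Proposition~\ref{prop:cone}}

Let $x$ be a solution. Thicken the disc $D$ provided by Lemma~\ref{lem:embed} to an embedding $\varphi\colon h_m\to C$. Because of the dual sphere, each $\varphi_\sigma\sqcup\varphi$ has simply connected complement. To extend the system to the cone, we must coherently deform the $f_\sigma$ to maps split along $\varphi$.

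The class of $D$ in $P$ is $D_m+xe$, and $r$ kills $xe$. So the maps $rf_\sigma$ can be coherently deformed rel.\ boundary to maps that equal $r\varphi^{-1}$ on the image of $\varphi$. Define $g_\sigma\colon C_\sigma\to M_\sigma$ to be $\varphi^{-1}$ on the image of $\varphi$, and to be the deformed map to $N_\sigma$ elsewhere. Then $g_\sigma$ is split along $\varphi$, and $rg_\sigma\simeq rf_\sigma$ coherently. The maps $g_\sigma$ and $f_\sigma$ agree on $H_2$, since for both the coefficient of $e$ is the intersection number with $D$. So $g_\sigma$ is a homotopy equivalence, and $f_\sigma\simeq\psi_\sigma g_\sigma$ for a class $\psi\in\pi_0\holim\A_\sigma$. The group $\pi_2\holim Y_\sigma$ injects into $\pi_2P$, so restricting to $D$ shows that
\[
\nu(\psi)=\theta(x).
\]

No $\psi_\sigma$ is the pinch map. To see this, note that the transverse preimage of $D_m$ under a self-map of $M$ rel.\ boundary is a spin surface, whose Arf invariant is a homotopy invariant. It vanishes for $f_\sigma$, extended to $M$, since this map is homotopic to the identity. For the composite of $g_\sigma$ and the pinch map, the preimage is the union of $D$ and a torus of Arf invariant one.

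So~\eqref{eq:dichotomy} applies. If $\psi$ is trivial we are done. Otherwise the lowest term of $\theta(x)$ is $\xi-\ol\xi\in R_j$ for some $j\geq1$. Choose $z\in\ai^j$ mapping to $-\xi$. By~\eqref{eq:adjust} there is a solution $x'$ with $\theta(x')\in R_{>j}$, and we start again with $x'$. The process stops, because $R_j=0$ for $j\geq m$.\qed

\section{Proof of the disjunction theorem}\label{sec:disj}

Keep the model $M$ and its $m$ colours. Let $S(N):=A(N)\hq G(N)^\delta$, where $\delta$ indicates the discrete topology. By the Mather-Thurston theorem~\cite{McD}, the map $BG(N)^\delta\to BG(N)$ is acyclic. So $S(N)$ is naturally homology equivalent to the fibre of $BG(N)\to BA(N)$.

\begin{proposition}\label{prop:structure}
The total cofibre of the $m$-cube $J\mapsto C_*(S(M_J))$ has no homology in degrees less than $m$.
\end{proposition}

\subsection{The complex of split handles}

Let $X_J$ be the fibre of $S(M_J)\to S(M)$.

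\begin{lemma}
The space $X_J$ is naturally equivalent to the disjoint union of the spaces $\Spl(\varphi)$ over all $J$-embeddings $\varphi$.
\end{lemma}

\begin{proof}
By definition $X_J$ is the disjoint union, over $\gamma\in G(M)/G(M_J)$, of the fibres of $A(M_J)\to A(M)$ over $\gamma^{-1}$. Setting $\varphi=\gamma|$ identifies this with a union of components of $\coprod\Spl(\varphi)$. We check that every component occurs. Given $f\in\Spl(\varphi)$, the homotopy equivalence from the complement of $\varphi$ to $M_J$ has a normal invariant in $H^2(M_J,\partial M_J;\Z/2)$. This group injects into $H^2(M,\partial M;\Z/2)$, where the invariant becomes that of $f\simeq\Id$. By simply connected surgery~\cite[Chapter~11]{FQ}, the equivalence is homotopic rel.\ boundary to a homeomorphism. So $f$ is homotopic through split maps to a homeomorphism, which lies in $G(M)$ by Theorem~\ref{thm:OP}.
\end{proof}

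Replace $J\mapsto X_J$ by a Reedy fibrant cube of Kan complexes in which $X_\emptyset$ is a point. The 0-simplices of the $X_J$ form a coloured complex $\mathbf X$. Up to homotopy, a system on $L$ is the same as a colour preserving map $L\to\mathbf X$. By fibrancy, whether it extends to a larger complex depends only on its homotopy class. The link of a vertex of colour $i$ arises in the same way from the model $M_{\{i\}}$ and the other $m-1$ colours.

The next lemma adapts a construction of Hodkinson and Otto~\cite{HO}.

\begin{lemma}\label{lem:flag}
For every finite coloured complex $L$, there is a finite coloured flag simplicial complex $L'$ and a colour preserving map $L'\to L$ whose augmented real chain map has a section.
\end{lemma}

\begin{proof}
We twice replace the simplices of $L$ by simplices with labelled vertices. First, for each pair $\tau\neq\tau'$ of simplices with the same vertices, give these vertices labels in $\Z/2$. Require the labels to sum to $0$ in a simplex containing $\tau$, and to $1$ in a simplex containing $\tau'$. The result is a simplicial complex. Second, for each minimal non-face $U$ with $|U|\geq3$, give the vertices of $U$ labels in $\{1,\dots,|U|-1\}$. Require these labels to be distinct within each simplex. By the pigeonhole principle, no pairwise adjacent set of labelled vertices lies over $U$. So the result is flag. In both steps, all labellings of a given face extend over a given simplex in the same positive number of ways. Hence averaging over all labellings is a chain map.
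\end{proof}

Given a system on $L$, call a reduced cycle $z$ in $L$ \emph{fillable} if it bounds in a finite coloured complex containing $L$ to which the system extends. By forming pushouts of coloured complexes, we see that fillability is unaffected by enlarging $L$ or by passing to a subcomplex that carries $z$. Likewise, the image of a fillable cycle under a map of complexes with systems is fillable.

\begin{lemma}\label{lem:fill}
Every cycle of degree $p\leq m-2$ is fillable.
\end{lemma}

\begin{proof}
We induct on $m$. The case $p=-1$ says that $\mathbf X$ is nonempty when $m\geq1$, which is clear. Let $p\geq0$, and let $v$ be a vertex of $L$. Write $z=v*\ell+z_0$, where $z_0$ does not involve $v$ and $\ell$ is a $(p-1)$-cycle in the link of $v$. By induction $\ell$ bounds in an extension $K$ of this link. So in $\widetilde L:=L\cup(v*K)$ the cycle $z$ is homologous to a cycle $z'$ not involving $v$, and no new vertex has the colour of $v$.

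Applying this to each vertex of colour $m$, we may assume that this colour does not occur in $L$. By Lemma~\ref{lem:flag} we may assume that $L$ is a flag simplicial complex. By Proposition~\ref{prop:cone}, $z$ is then fillable after finitely many moves.

It remains to show that fillability is locally constant along a move at $v$. At a given time, construct $\widetilde L$ and $z'$ as above. The finitely many handles of $K$ are disjoint from $\varphi_v$, and remain so for nearby times. For those times the move lifts to a move of the system on $\widetilde L$. The lift restricts on $L$ to the given systems, up to homotopy. On $\widetilde L\sm v$ it keeps the embeddings fixed, so there it is a homotopy of systems. Hence it does not affect the fillability of $z'$, nor therefore that of $z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
Let $|X|$ be the homotopy colimit of the $X_J$ over $J\neq\emptyset$. It suffices to prove that $|X|$ is $(m-2)$-acyclic, meaning that its reduced homology vanishes in degrees at most $m-2$. By Lemma~\ref{lem:fill}, the link in $\mathbf X$ of each simplex with $l\geq0$ vertices is $(m-l-2)$-acyclic. We show by induction on $m$ that this implies the claim, for any Reedy fibrant cube $X$ with $X_\emptyset$ a point.

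For a set $I$ of colours, let $X^I_J\subseteq X_J$ be the preimage of the set of 0-simplices of $X_{J\cap I}$. The cube $X^I$ is Reedy fibrant and has the same 0-simplices as $X$. It is $X$ when $I=\emptyset$, and $\mathbf X$ when $I$ contains all the colours. Let $i\notin I$, and let $B\subseteq|X^I|$ be the part that does not involve the colour $i$. The space $|X^I|$ is obtained from $B$ by coning off, fibrewise over $X_{\{i\}}$, the links of the points of $X_{\{i\}}$. These links are $(m-3)$-acyclic by induction on $m$. So $B\to|X^I|$ is onto on reduced homology in degrees at most $m-2$. It factors through $|X^{I\cup\{i\}}|$. The claim follows by downward induction on $I$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:disjunction}}

Proposition~\ref{prop:structure} applies to every face of the cube $J\mapsto C_*(S(N_J))$, so this cube is steep.

The rational homotopy groups of a wedge of spheres are spanned by iterated Whitehead products. So the map $\beta_*$ in~\eqref{eq:cells} is rationally onto. Hence, for $n\geq2$, the group $\pi_nBA(N_J)\otimes\R$ is the kernel of $\beta_*$ on $H_2(N_J)\otimes\pi_{n+1}N_J\otimes\R$. This is a split cube with types $|I|\leq n+1\leq3n/2$. Let $\mathfrak g_J$ be Quillen's functorial Lie model~\cite{Qu69} of the simply connected space $BA(N_J)$. By Lemma~\ref{lem:steep} and the Postnikov filtration, the cube $\mathfrak g_J[1]$ is steep. The enveloping algebra of $\mathfrak g_J$ is naturally equivalent to $C_*(A(N_J))$. So $C_*(BG(N_J))$ is naturally equivalent to the Chevalley-Eilenberg complex of $\mathfrak g_J$ with coefficients in $C_*(S(N_J))$. This has a filtration with quotients
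\[
\Sym^p(\mathfrak g_J[1])\otimes C_*(S(N_J)),
\]
and so it is steep.

Finally, consider the fibration $\Fr_0(N_J)\to T(N_J)\to BG(N_J)$, which has simply connected base. By~\eqref{eq:framings}, the real homotopy groups of the fibre are extensions of cubes of types $|I|\leq1$. The fibre is a connected H-space, so $H_n(\Fr_0(N_J))$ has a finite filtration by split cubes with types $|I|\leq n$. The fibrewise Postnikov filtration of $C_*(T(N_J))$ has quotients $C_*(BG(N_J))\otimes H_n(\Fr_0(N_J))[n]$. These are steep by Lemma~\ref{lem:steep}, which completes the proof.\qed

\section{Stable smoothing of families}\label{sec:smoothing}

Let $Z$ be a smooth 4-manifold. A $p$-simplex of $\Sm(Z)$ is a smooth structure on $\Delta^p\times Z$, standard near $\Delta^p\times\partial Z$, for which the projection to $\Delta^p$ is a submersion. Taking vertical tangent bundles gives a map from $\Sm(Z)$ to the space $\Lift(Z)$ of vector bundle structures on the topological tangent bundle, rel.\ boundary~\cite[Essay~V]{KS}. Let $\cY(Z)$ be its fibre over the standard structure.

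For a model $N$, the space $\cY(N)$ is the fibre of the forgetful map from the moduli space of framed smooth manifolds to that of framed topological manifolds. Pulling this map back to $T(N)$ gives a fibration
\[
\cY(N)\longrightarrow\Tsm(N)\longrightarrow T(N).
\]
Write $\cY_\infty:=\colim_n\cY(W_n)$.

\begin{proposition}\label{prop:smoothing}
The space $\cY_\infty$ is acyclic. Hence $\Tsm(W(J))\to T(W(J))$ is a homology equivalence for $J\neq\emptyset$.
\end{proposition}

This is a version for families of sum-stable smoothing~\cite{LS}, \cite[\S8.6]{FQ}. As in the work of Gomez-Lopez and Kupers~\cite{GLK} in other dimensions, we compare the two categories after delooping. There the manifolds are open, and smoothing theory is available.

To see the last point, note that $\Sm$ is a microflexible sheaf. Indeed, near a compact set and for a short time, a deformation of a family of smoothings is induced by a family of topological isotopies, obtained by lifting a vector field along the submersion. These isotopies extend by~\cite{EK}. So Gromov's h-principle~\cite[\S2.2]{Gro} applies. It shows that $\cY(Z)$ is weakly contractible if $Z$ can be isotoped, rel.\ $\partial Z$, into a neighbourhood of the union of $\partial Z$ and a polyhedron of positive codimension. The same holds relative to a larger closed subset.

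\subsection{Cutting an exotic cylinder}

We stabilise $D^3\times\R$ by taking boundary connected sums with copies of $W_1$. Fix infinitely many disjoint sites for such sums in each $\partial D^3\times(a,a+1)$, $a\in\Z$. Only finitely many will be in use at a time. Call $D^3\times\{a\}$ the \emph{cut at $a$}.

\begin{lemma}\label{lem:cut}
Suppose a smoothing of $D^3\times\R$ rel.\ boundary maps to the standard component of $\Lift(D^3\times\R)$. After stabilisation, a compactly supported isotopy rel.\ boundary makes it standard near the cut at $0$.
\end{lemma}

\begin{proof}
Choose a smooth connected 3-manifold $\Sigma$ that separates the ends and agrees with the cut near the boundary. Choose a smooth spin cobordism $V$ rel.\ boundary from $\Sigma$ to $D^3$, built from 2-handles. The union of $V$ and the region between $\Sigma$ and a cut far to the left is a spin topological manifold with boundary $S^3$. By hypothesis its Kirby-Siebenmann invariant vanishes, so its signature is divisible by $16$. After adding copies of $\pm K3$ to $V$, the signature is zero.

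Cut along $\Sigma$ and insert $V\cup_{D^3}-V$. This amounts to surgery on the attaching circles of the handles, with spin framings. The ambient manifold is simply connected, so the result is a stabilisation of the given smoothing. It contains a smooth 3-disc separating the ends. Both sides are simply connected and have even unimodular forms of signature zero, which are therefore hyperbolic. Place the corresponding numbers of summands at sites on either side of the cut at $0$.

By Wall~\cite{Wal1}, every isometry of $H_2(W_n)$ is induced by a diffeomorphism rel.\ boundary if $n\geq2$. So we may assume that the disc and the cut split the homology in the same way. By Freedman's classification~\cite{Fre}, a compactly supported homeomorphism takes the cut to the disc, is smooth near the cut, and is the identity on homology. It is isotopic to the identity by Theorem~\ref{thm:OP}.
\end{proof}

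For integers $a<b$, let $\cC(a,b)\simeq\cY_\infty$ be the colimit of $\cY$ over all stabilisations of $D^3\times[a,b]$. Gluing makes these the morphism spaces of a nonunital category $\cC$ with set of objects $\Z$. The standard smoothings form a subcategory with contractible classifying space. So there are suspension maps $\Sigma\cC(a,b)\to B\cC$.

\begin{lemma}\label{lem:null}
For every map $B\to\cC(a,b)$ from a finite complex, the composite $\Sigma B_+\to B\cC$ is null homotopic.
\end{lemma}

\begin{proof}
Let $Z$ be the relevant stabilisation of $D^3\times\R$. Suppose that a family in $\cY(Z)$ is standard near a chosen cut over each member of a finite open cover of its base. A partition of unity and the regions between consecutive cuts then define a map from the base to $B\cC$.

Extend the given family by the standard structure to a map $y\colon B\to\cY(Z)$. We define a family with cuts over $B\times\partial D^2$ by concatenating four paths. First keep $y$ fixed and pass from the cut at $a$ to the cut at $b$. Second, deform $y$ to the standard structure rel.\ the part of $Z$ to the right of $b$. Third, pass back to the cut at $a$. Fourth, deform back to $y$ rel.\ the part to the left of $a$. The deformations exist by the h-principle. The resulting family of loops in $B\cC$ is the one in the statement. By the h-principle again, the family in $\cY(Z)$ extends over $Q:=B\times D^2$, and we may take it to be radially constant on a collar of $B\times\partial D^2$. It remains to extend the cuts.

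Choose $\dim Q+1$ disjoint slabs $D^3\times(n-1,n+1)$, away from the cuts and sites used so far. Apply Lemma~\ref{lem:cut} to one of these slabs at a point of $Q$. On any compact set, the smoothings at nearby points are carried to this one by small isotopies. So over a contractible neighbourhood of the point, after stabilisation, a deformation supported in the slab makes the smoothings standard near the cut at $n$. There the path of vector bundle structures defines an element of $\pi_4(\Top(4)/\Orth(4))=0$, so it can be made constant too.

Cover the complement of the collar by $\dim Q+1$ finite families of sufficiently small open sets, with disjoint closures within each family. Assign one slab to each family. The deformations, damped by bump functions, can then be performed simultaneously. This extends the cuts, and hence the map to $B\cC$, over $Q$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:smoothing}}

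We first show that $\cY_\infty$ is connected. By Wall's theorems~\cite{Wal1,Wal2}, every smoothing of $W_n$ is stably diffeomorphic rel.\ boundary to the standard one, by a map inducing the identity on homology. By Theorem~\ref{thm:OP} it is stably isotopic to the standard one. So $\pi_0\cY_\infty$ is the colimit of the cokernels of $\pi_1\Sm(W_n)\to\pi_1\Lift(W_n)$. The group $\pi_1\Lift(W_n)$ is abelian. Indeed, it is generated by the central image of $\pi_5(\Top(4)/\Orth(4))$ and by the image of the abelian group $\pi_1\Map_*(W_n/\partial W_n,S^3)$, under a generator $S^3\to\Top(4)/\Orth(4)$. Thus $\colim_{a,b}\pi_0\cC(a,b)\cong\pi_0\cY_\infty$ is an abelian group, in which gluing is addition. It receives a homomorphism from $\pi_1B\cC$ that takes the suspension of each morphism to its class. By Lemma~\ref{lem:null} it is trivial.

Now let $j\geq1$, and suppose that $\widetilde H_i(\cY_\infty)=0$ for $i<j$. Consider the spectral sequence of the skeletal filtration of $B\cC$. The bottom row of the $E^2$ page is the homology of a point, and the rows $0<i<j$ vanish. The K\"unneth theorem gives
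\[
E^2_{1,j}=\colim_{a,b}H_j(\cC(a,b))\cong H_j(\cY_\infty).
\]
No differential can hit this group, so suspension embeds it in $H_{j+1}(B\cC)$. By Lemma~\ref{lem:null} it vanishes.\qed

\section{Configuration space integrals}\label{sec:integrals}

Fix $g$, $k$, and $q$. In this section $N$ ranges over the manifolds formed from $W_g$ and a finite initial segment of each of the $k$ blocks. Let $\Gamma(N)\subseteq\pi_0\Homeo(N,\partial N)$ be the stabiliser of the homotopy class of the framing. It has finite index in the isometry group of $H_2(N)$, since $\pi_4\Top(4)$ is finite. The space $T(N)$ is a $\Gamma(N)$-cover of a component of the moduli space of framed topological manifolds, so $\Gamma(N)$ acts on $T(N)$ and on $\Tsm(N)$.

\begin{proposition}\label{prop:integrals}
After replacing $\Tsm$ by an equivalent functor, there are chain maps
\[
\cI\colon C_*(\Tsm(N))\longrightarrow\cG(H_2(N)),
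\]
defined in degrees at most $q$, natural in $N$, and $\Gamma(N)$-equivariant. In cohomology, the dual map is multiplicative on graphs without edges, and takes the vertex with hairs $u_1,\dots,u_l\in H^2(N)$ to the fibre integral of $u_1\cdots u_l$.
\end{proposition}

For a single $N$ such a map comes from Kontsevich's integrals~\cite{Kon}, with cohomology decorations as in~\cite{CW}. What we need is strict naturality, which is a locality property in the spirit of~\cite{KT}. We obtain it by controlling the propagator over a tree.

\subsection{Propagators}

Let $X$ be a bundle of framed 4-manifolds. Suppose we are given closed 2-forms $\alpha_u$ on $X$, with fibrewise compact support, representing the classes $u$ in degree two and depending linearly on $u$. Put $\Omega(x,y)=\sum\alpha_{u_i}(x)\alpha_{u^i}(y)$, summed over dual bases for the intersection form. A \emph{propagator} is a symmetric 3-form $\omega$ on the real blow-up of the fibrewise diagonal, such that $d\omega=\pm\Omega$ and whose restriction to the boundary sphere bundle is $\vol+\,\zeta$. Here $\vol$ is the unit volume form of $S^3$, pulled back using the framing, and $\zeta$ is some 3-form on $X$. The sign depends only on orientation conventions.

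\begin{lemma}\label{lem:extend}
Let $X\to\Delta^p$ have fibre a smoothing of some $W_n$. Suppose the forms $\alpha_u$ and $\omega$ are given over $\partial\Delta^p$, and that $\omega$ is also given near the pairs with a point in the boundary of the fibre. Then they extend over $\Delta^p$.
\end{lemma}

\begin{proof}
The forms $\alpha_u$ extend because $H^i(W_n,\partial W_n)=0$ for $i<2$. The forms on the blow-up whose boundary values are pulled back from the diagonal compute the cohomology of the fibrewise square. So the obstruction to extending $\omega$ lies in $H^{4-p}(W_n\times W_n,\partial(W_n\times W_n))$. This vanishes for $p>0$. For $p=0$ it injects into $H^4(W_n\times W_n)$. There the obstruction is the difference between the class of the diagonal and $[\Omega]$, which is zero. Finally, average to make $\omega$ symmetric.
\end{proof}

Let $\tr_\infty\subseteq\R^2\subseteq\R^4$ be a union of $k$ rays from the origin, and let $X_0$ be a thin open regular neighbourhood of it. Choose smooth maps $c\colon X_0\to\tr_\infty$ and $\rho\colon X_0\to[0,\infty)$, with $(c,\rho)$ proper, that play the roles of projection and radial coordinate. Choose also a smooth homotopy $c_s$ from $\Id$ to $c$ in $X_0$, which moves points by less than $1/10$ and never increases $\rho$. The \emph{sites} are the origin and a sequence of points on each ray, at mutual distances greater than $20q$. We arrange that for each site $p$ the set $B_p:=\{\rho=0,\ c=p\}$ is a 4-ball.

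Let $\chi$ be a smooth cutoff function, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For $x\neq y$ set
\[
s(y,x):=1-\big(1-\chi(|c(x)-c(y)|)\big)\big(1-\chi(\rho(x)-\rho(y))\big).
\]
The vector $c_{s(y,x)}(y)-c_{s(x,y)}(x)$ is nonzero. This is clear if $|c(x)-c(y)|>\frac12$. Otherwise at most one point moves, and it keeps a smaller value of $\rho$ than the other. Let $\omega_0$ be the pullback of the volume form of $S^3$ by the direction of this vector. It is closed and symmetric, and it has the following properties.
\begin{enumerate}
\item[(P1)] Where $\rho(x)\geq\rho(y)+1$, it is pulled back along $(x,y)\mapsto(x,c(y))$.
\item[(P2)] It vanishes where $|c(x)-c(y)|\geq1$, since there the direction lies in a circle.
\end{enumerate}

Form $X$ from $X_0$ by connected sum with $S^2\times S^2$ in each $B_p$, using $g$ copies at the origin. For a compact subtree $\tr\ni0$, each of whose arms ends just beyond a site, put
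\[
N:=\{\rho\leq2,\ c\in\tr\},\qquad N^+:=\{\rho\leq3,\ \operatorname{dist}(c,\tr)\leq3\}.
\]
Up to collars, the manifolds $N$ are those of Proposition~\ref{prop:integrals}, with one ray for each block. Extend their framings over $X$.

Away from the $B_p$, the forms $\vol$ for this framing and for the Euclidean framing differ by a form pulled back from $X$ and an exact form, by the Gysin sequence. So adding an exact form supported very near the diagonal makes $\omega_0$ a propagator there. Choose the $\alpha_u$ for each site with support in that site, and use Lemma~\ref{lem:extend} to redefine $\omega_0$ on pairs in $\{\rho\leq1,\ |c-p|\leq1\}$. We obtain a \emph{background} propagator on $X$. It satisfies (P1), and it satisfies (P2) with $3$ in place of $1$.

A simplex of $\Tsm(N)$ gives a smooth framed bundle with trivialised homology. Extend it by the trivial bundle with fibre $X\sm N$. A \emph{decoration} of this bundle consists of:
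\begin{itemize}
\item a smooth extension of $c$ that maps the fibres $N$ to $\tr$;
\item forms $\alpha_u$ supported in the fibres $N$, for $u\in H^2(N)$, while the sites outside $N$ keep their background forms;
\item a propagator that equals the background on pairs with a point outside $N^+$.
\end{itemize}
The last condition makes sense by (P1) and (P2): if $x\notin N^+$ and $y\in N$, the background depends on $y$ only through $c(y)$. Decorations extend from $\partial\Delta^p$ to $\Delta^p$. For $c$ one scales towards the origin, and for the forms one uses Lemma~\ref{lem:extend}. So we may replace $\Tsm(N)$ by the equivalent simplicial set of decorated simplices. A decoration for $N$ is also one for any larger $N'$, so this replacement is a functor.

\subsection{Proof of Proposition~\ref{prop:integrals}}

The dual of $\cG(H_2(N))$ is the free graded commutative algebra on connected graphs with hairs labelled by $H^2(N)$. Its differential contracts an edge that is not a loop, or cuts an edge into two hairs labelled by $\sum u_i\otimes u^i$. Let $\Theta$ be a connected graph of degree at most $q$. By~\eqref{eq:degree} it has $V\leq2q$ vertices. Assign $\omega$ to each edge, $\zeta$ to each loop, and $\alpha_u$ to each hair labelled $u$. We will integrate the product of these forms along the fibres of the bundle of configuration spaces of $V$ points in $X$, compactified along the diagonals in the usual way.

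\emph{The integrand has fibrewise compact support.} If no vertex lies in $N^+$, the integrand is pulled back from a single configuration space of dimension $4V$. It then vanishes, since its degree exceeds $4V$. By (P2), the integrand therefore vanishes whenever $c$ sends some vertex further than $6q+3$ from $\tr$.

Next suppose that some vertex has $\rho>V+3$. Regard $\rho$ as being at most $2$ on the fibres $N$. There is then a number $t\geq2$ such that every vertex has $\rho<t$ or $\rho>t+1$, and the second kind occurs. Let there be $V'$ vertices of the second kind, with $E'$ edges among them and $E''$ edges joining them to the others. We may assume that they carry no hairs, since the $\alpha_u$ vanish there. Then $2E'+E''\geq3V'$. By (P1), and because $c$ has rank at most one, the product of the forms on these edges is pulled back along a map of rank at most $4V'+E''$. Its degree is
\[
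3E'+3E''\geq\tfrac92V'+\tfrac32E''>4V'+E'',
\]
so it vanishes. This proves compact support, and so the integral defines a form $\cI^*(\Theta)$ on $\Tsm(N)$. Extend $\cI^*$ multiplicatively.

\emph{Naturality.} By the first step and the spacing of the sites, the integrand vanishes identically if some hair is labelled by a class from a site outside $N$. This is precisely naturality in $N$.

\emph{The differential.} Apply Stokes' theorem. The equations $d\omega=\pm\Omega$ and $d\zeta=\pm\Omega|_{x=y}$ produce the terms that cut an edge. Only classes from $N$ contribute, by the previous step. On a face where a set of vertices collide, each edge between them contributes $\vol+\,\zeta$. Expanding, we obtain integrals of products of forms $\vol$ over configurations in $\R^4$ modulo translation and scaling. Such an integral is $1$ for two points joined by one edge, which produces the contraction terms. All others vanish, by Kontsevich's argument~\cite{Kon}: a vertex of valence at most one gives zero by a dimension count, a bivalent vertex gives zero by a symmetry, and if all valences are at least three then the degree exceeds the dimension.

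So $\cI^*$ commutes with the differentials. Integrating over simplices and dualising gives $\cI$. Equivariance and the last assertion hold by construction.\qed

\section{Proof of the stable comparison}\label{sec:stable}

Fix $J\neq\emptyset$, and let $\Lambda$ be the set of all $W_1$-summands of $W(J)$. For $U\subseteq\Lambda$, write $W_U$ for the sum of the summands in $U$, and put $H_U:=H_2(W_U)$ and $\Gamma_U:=\Gamma(W_U)$, taking colimits if $U$ is infinite. Since $\pi_0\Fr(W_U)$ does not depend on $U$, the group $\Gamma_{\Lambda\sm U}$ is the pointwise stabiliser of $H_U$ in $\Gamma_\Lambda$.

\subsection{Modules of finite degree}

Say that a $\Gamma_U$-module $V$ has \emph{degree less than $r$} if
\[
(\gamma_1-1)\cdots(\gamma_r-1)V=0
\]
whenever $\gamma_i\in\Gamma_{U_i}$ for disjoint finite sets $U_i\subseteq U$. This is a variant of the weak degree of~\cite{DV}; compare also the use of unipotence in~\cite{Gai}. Modules of finite degree are closed under subquotients and extensions, and $H_U^{\otimes r}$ has degree less than $r+1$.

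\begin{lemma}\label{lem:nakayama}
If $V$ is a nonzero $\Gamma_\Lambda$-module of finite degree, then $H_0(\Gamma_{\Lambda\sm U};V)\neq0$ for some finite $U$.
\end{lemma}

\begin{proof}
Choose a longest product $(\gamma_1-1)\cdots(\gamma_r-1)$ as above that is nonzero on $V$, allowing $r=0$. Put $U=\bigcup U_i$. By maximality, the product factors through the coinvariants of $\Gamma_{\Lambda\sm U}$.
\end{proof}

\begin{lemma}\label{lem:finitedegree}
For each $j$ there is an $r(j)$ such that $H_j(T(W_U))$ has degree less than $r(j)$ for all $U$.
\end{lemma}

\begin{proof}
We induct on $j$, and may assume that $U$ is finite. Let $\gamma_i\in\Gamma_{U_i}$ be a long sequence as in the definition. Fix $r>3j/2$, and consider the $r$-cube obtained by omitting some of $U_1,\dots,U_r$ from $U$. The $\gamma_i$ with $i>r$ act on this cube. By Theorem~\ref{thm:disjunction}, the homotopy colimit of its non-terminal vertices maps onto $H_j(T(W_U))$.

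Let $V\subseteq H_j(T(W_U))$ be the sum of the images of the groups $H_j(T(W_{U\sm U_i}))$, $i\leq r$. By the Mayer-Vietoris spectral sequence, the quotient by $V$ has a filtration of length at most $j$, whose graded pieces are subquotients of sums of groups $H_l(T(W_{U'}))$ with $l<j$. By induction, a product of a bounded number of the $\gamma_i-1$ with $i>r$ carries $H_j(T(W_U))$ into $V$. For $i\leq r$, the class $\gamma_i$ is supported on a copy of $W_{U_i}$ disjoint from a copy of $W_{U\sm U_i}$, and preserves the framing there up to homotopy. So it acts trivially on the image of $H_j(T(W_{U\sm U_i}))$. The $\gamma_i$ commute, and hence $(\gamma_1-1)\cdots(\gamma_r-1)V=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stable}}

We use three known results.

\begin{enumerate}
\item\label{it:borel} (Borel~\cite{Bor1,Bor2}; see \cite[\S2]{KRW1}.) Let $\Gamma$ have finite index in $\Orth_{n,n}(\Z)$, and let $V$ be a fixed tensor power of the standard real representation. In a range of degrees tending to infinity with $n$,
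\[
H^*(\Gamma;V)=\R[b_1,b_2,\dots]\otimes V^{\Orth_{n,n}(\R)}.
\]
Here $b_i$ is a rational class of degree $4i$, a component of the Pontryagin character of the difference between maximal positive and negative subbundles of the standard flat bundle.
\item\label{it:signature} (The family signature theorem, in the topological category~\cite{RW}.) After rescaling the $b_i$, the pullback of $b_i$ to $B\Homeo(W_n,\partial W_n)$ is the fibre integral of $\mathsf{L}_{i+1}$.
\item\label{it:GRW} (Galatius and Randal-Williams~\cite[Theorem~1.5]{GRW2}, valid in dimension four.) Let $H$ be free abelian of finite rank. Consider a moduli space of framed smooth 4-manifolds with a 2-connected map to $K(H,2)$, with a fixed nonempty boundary. After infinite stabilisation by $W_1$, each component has the homology of $\Omega^\infty_0(\Sigma^{\infty-4}K(H,2)_+)$. Its real cohomology is thus the free commutative algebra on $\bigoplus_{l\geq3}\Sym^l(H^*\otimes\R)$, via fibre integration.
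\end{enumerate}

Let $\Gamma$ be the group $\Gamma_\Lambda$ for $J=\{1,\dots,k\}$. Model $\cE$ as the $\Gamma$-cover of the fibre of
\[
(b_i)\colon B\Gamma\longrightarrow\textstyle\prod_{i\geq1}K(\Q,4i).
\]
The group $\Gamma$ acts trivially on $H_*(\cE)$. Choose a homotopy realising~\eqref{it:signature} on the classifying space of the stable homeomorphism group. A framing trivialises each $\mathsf{L}_{i+1}$, and so trivialises each $b_i$. This gives an equivariant map $T(W(\{1,\dots,k\}))\to\cE$. Over $T(D^4)$ the underlying bundle is trivial. So there this map is the integral of the difference of two trivialisations of $\mathsf{L}_{i+1}$, which is $\Omega^5\mathsf{L}_{i+1}$.

Combine this map with $\cI$, using the Alexander-Whitney diagonal. We obtain a zigzag
\begin{equation}\label{eq:zigzag}
C_*(T(W(J)))\longleftarrow C_*(\Tsm(W(J)))\longrightarrow\cG(H_\Lambda)\otimes C_*(\cE),
\end{equation}
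which is natural in $J$, equivariant, and compatible with the maps to $C_*(\cE)$. Here we apply Proposition~\ref{prop:integrals} with $q+3$ in place of $q$, and all statements below refer to degrees at most $q+1$. The left map is a homology equivalence by Proposition~\ref{prop:smoothing}.

Let $Z$ be the cone of the right map. Its homology groups have finite degree, by Lemma~\ref{lem:finitedegree}. If one of them is nonzero, apply Lemma~\ref{lem:nakayama} to the lowest. This shows that the homotopy orbits of $Z$ under $\Gamma':=\Gamma_{\Lambda\sm U}$ have nonzero homology, for some finite $U$. So it suffices to prove that the right map in~\eqref{eq:zigzag} is an equivalence on homotopy orbits under each such $\Gamma'$.

The space $\Tsm(W(J))\hq\Gamma'$ classifies stable framed smooth bundles in which the summand $H_U$ of the homology is trivialised. It is connected by Proposition~\ref{prop:smoothing}. The space of maps $W_n\to K(H_U,2)$ rel.\ boundary is homotopy discrete, so orthogonal projection to $H_U$ identifies our space with a component of the space in~\eqref{it:GRW}. By Proposition~\ref{prop:integrals}, its cohomology is freely generated by the images of the single vertices with hairs labelled by $H_U^*$.

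Now consider the target. By~\eqref{it:borel}, the cohomology of $\Gamma'$ with coefficients in a tensor power of $H_{\Lambda\sm U}$ is free over $\R[b_1,b_2,\dots]$. Passing to $\cE\hq\Gamma'$ kills the $b_i$ and leaves the invariants. So the cohomology of the homotopy orbits of the target is computed by the complex of graph cochains invariant under the orthogonal group of $H_{\Lambda\sm U}$, in the limit of large rank.

We compute it as in~\cite{KRW1,FNW}. By classical invariant theory, the hairs labelled by $H_{\Lambda\sm U}$ are joined in pairs, which we draw as dashed edges. Thus the complex is spanned by graphs with solid edges of degree three, dashed edges of degree four, and hairs labelled by $H_U^*$. The differential turns a solid edge into a dashed edge, or contracts it, or cuts it into two hairs. The last two operations decrease the total number of edges. Filter by this number; the filtration is finite in each degree. In the associated graded complex, each underlying graph contributes the coinvariants, under its finite automorphism group, of a tensor product with one acyclic two-term complex for each edge. So only graphs without edges survive. Hence the cohomology is freely generated by the single vertices with hairs labelled by $H_U^*$.

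The map on homotopy orbits matches these generators, so it is an equivalence. Therefore $Z$ is acyclic in our range. This completes the proof of Theorem~\ref{thm:stable}, and with it the proofs of Theorems~\ref{thmA} and~\ref{thmB}.\qed

\begin{thebibliography}{GGHKP}

\bibitem[BB58]{BB} W.~D.~Barcus and M.~G.~Barratt, \emph{On the homotopy classification of the extensions of a fixed map}, Trans. Amer. Math. Soc. 88 (1958).

\bibitem[BM01]{BM} D.~Bar-Natan and B.~McKay, \emph{Graph cohomology -- an overview and some computations}, preprint, 2001.

\bibitem[Bor74]{Bor1} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).

\bibitem[Bor81]{Bor2} A.~Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. 14, Birkh\"auser, 1981.

\bibitem[BoW26]{BoW} B.~Botvinnik and T.~Watanabe, \emph{Brunnian links and Kontsevich graph complex I}, arXiv:2601.08200.

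\bibitem[BL87]{BL} R.~Brown and J.-L.~Loday, \emph{Homotopical excision, and Hurewicz theorems, for $n$-cubes of spaces}, Proc. London Math. Soc. 54 (1987).

\bibitem[BrW24]{BrW} S.~Brun and T.~Willwacher, \emph{Graph homology computations}, New York J. Math. 30 (2024).

\bibitem[CW23]{CW} R.~Campos and T.~Willwacher, \emph{A model for configuration spaces of points}, Algebr. Geom. Topol. 23 (2023).

\bibitem[DV19]{DV} A.~Djament and C.~Vespa, \emph{Foncteurs faiblement polynomiaux}, Int. Math. Res. Not. (2019).

\bibitem[EK71]{EK} R.~D.~Edwards and R.~C.~Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

\bibitem[FNW23]{FNW} M.~Felder, F.~Naef, and T.~Willwacher, \emph{Stable cohomology of graph complexes}, Selecta Math. 29 (2023).

\bibitem[Fre82]{Fre} M.~H.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem[FQ90]{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

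\bibitem[GGHKP]{GGHKP} D.~Gabai, D.~Gay, D.~Hartman, V.~Krushkal, and M.~Powell, \emph{Pseudo-isotopies of simply connected 4-manifolds}, arXiv:2311.11196.

\bibitem[Gai26]{Gai} A.~A.~Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.

\bibitem[GRW17]{GRW2} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. 186 (2017).

\bibitem[GRW18]{GRW1} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. 31 (2018).

\bibitem[GRW23]{GRW3} S.~Galatius and O.~Randal-Williams, \emph{Algebraic independence of topological Pontryagin classes}, J. Reine Angew. Math. 802 (2023).

\bibitem[GLK18]{GLK} M.~Gomez-Lopez and A.~Kupers, \emph{The homotopy type of the topological cobordism category}, arXiv:1810.05277.

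\bibitem[Goo92]{Goo} T.~G.~Goodwillie, \emph{Calculus II: analytic functors}, K-Theory 5 (1992).

\bibitem[GK15]{GK} T.~G.~Goodwillie and J.~R.~Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).

\bibitem[Gro86]{Gro} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[HO03]{HO} I.~Hodkinson and M.~Otto, \emph{Finite conformal hypergraph covers and Gaifman cliques in finite structures}, Bull. Symbolic Logic 9 (2003).

\bibitem[KPRT24]{KPRT} D.~Kasprowski, M.~Powell, A.~Ray, and P.~Teichner, \emph{Embedding surfaces in 4-manifolds}, Geom. Topol. 28 (2024).

\bibitem[KS77]{KS} R.~C.~Kirby and L.~C.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton University Press, 1977.

\bibitem[Kon94]{Kon} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol.~II, Birkh\"auser, 1994.

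\bibitem[KK25]{KK} M.~Krannich and A.~Kupers, \emph{Pontryagin-Weiss classes and a rational decomposition of spaces of homeomorphisms}, arXiv:2504.20265.

\bibitem[KT99]{KT} G.~Kuperberg and D.~P.~Thurston, \emph{Perturbative 3-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.

\bibitem[KRW20]{KRW1} A.~Kupers and O.~Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi 8 (2020).

\bibitem[KRW25]{KRW2} A.~Kupers and O.~Randal-Williams, \emph{On diffeomorphisms of even-dimensional discs}, J. Amer. Math. Soc. 38 (2025).

\bibitem[LS71]{LS} R.~Lashof and J.~Shaneson, \emph{Smoothing 4-manifolds}, Invent. Math. 14 (1971).

\bibitem[LX23]{LX} J.~Lin and Y.~Xie, \emph{Configuration space integrals and formal smooth structures}, arXiv:2310.14156.

\bibitem[McD80]{McD} D.~McDuff, \emph{The homology of some groups of diffeomorphisms}, Comment. Math. Helv. 55 (1980).

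\bibitem[OP22]{OP} P.~Orson and M.~Powell, \emph{Mapping class groups of simply connected 4-manifolds with boundary}, arXiv preprint, 2022.

\bibitem[Per86]{Per} B.~Perron, \emph{Pseudo-isotopies et isotopies en dimension quatre dans la cat\'egorie topologique}, Topology 25 (1986).

\bibitem[Qui69]{Qu69} D.~Quillen, \emph{Rational homotopy theory}, Ann. of Math. 90 (1969).

\bibitem[Qui86]{Qui} F.~Quinn, \emph{Isotopy of 4-manifolds}, J. Differential Geom. 24 (1986).

\bibitem[RW24]{RW} O.~Randal-Williams, \emph{The family signature theorem}, Proc. Roy. Soc. Edinburgh Sect. A 154 (2024).

\bibitem[ST19]{ST} R.~Schneiderman and P.~Teichner, \emph{The group of disjoint 2-spheres in 4-space}, Ann. of Math. 190 (2019).

\bibitem[Wal64a]{Wal1} C.~T.~C.~Wall, \emph{Diffeomorphisms of 4-manifolds}, J. London Math. Soc. 39 (1964).

\bibitem[Wal64b]{Wal2} C.~T.~C.~Wall, \emph{On simply-connected 4-manifolds}, J. London Math. Soc. 39 (1964).

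\bibitem[Wat18]{Wat} T.~Watanabe, \emph{Some exotic nontrivial elements of the rational homotopy groups of $\mathrm{Diff}(S^4)$}, arXiv:1812.02448.

\bibitem[Wei21]{Wei} M.~Weiss, \emph{Rational Pontryagin classes of Euclidean fiber bundles}, Geom. Topol. 25 (2021).

\bibitem[Wil15]{Wil} T.~Willwacher, \emph{M.~Kontsevich's graph complex and the Grothendieck-Teichm\"uller Lie algebra}, Invent. Math. 200 (2015).

\end{thebibliography}
\end{document}
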